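\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem,booktabs}
\usepackage[round,authoryear]{natbib}
\usepackage{hyperref}
\hypersetup{hidelinks}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Gam}{\Gamma}
\title[Inseparable Obstructions and Forced Resolutions]
{Inseparable Obstructions and Forced Resolutions for Smooth Projectivization}
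\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Over every imperfect field, we construct a smooth proper rational
threefold that is not the image of any smooth projective variety, and a
smooth proper algebraic space of dimension three that is not birational
to any smooth proper scheme. Thus Moishezon's projectivization theorem
fails over these fields. Over an algebraically closed field, we attach
to every proper variety $V$ of dimension $n$ a smooth proper rational
variety of dimension $n+5$, with an automorphism whose order is fixed
and prime to the characteristic. On every smooth projective modification
to which the automorphism lifts, one component of its fixed locus is a
resolution of $V$. More generally, for finite groups of order prime to
the characteristic, equivariant projectivization of smooth proper
varieties is equivalent to equivariant resolution of singularities.
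A canonical smooth projectivization in characteristic $p$ would therefore
prove resolution in every dimension. Finally, without any group action,
projectivization by blow-ups with smooth centers implies that
$V\times\PP^1\times\PP^1$ has a resolution for every $V$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

In characteristic zero, a smooth proper variety becomes projective after
finitely many blow-ups with smooth centers. For toric varieties this
holds over any field, and in both settings the blow-ups can be chosen
canonically. We study the remaining case, that of arbitrary smooth proper
varieties in positive characteristic. Since the input has no
singularities, one might expect the problem to be easier than resolution.
The answer depends on the ground field. Over an imperfect field, a smooth
projective modification need not exist. Over an algebraically closed
field, finding one that respects tame symmetries is exactly as hard as
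resolving singularities with the same requirement.

\subsection{Conventions and notation}
A \emph{variety} over a field $k$ is an integral separated $k$-scheme of
finite type. \emph{Smooth} always means smooth over $k$; when $k$ is
imperfect, this is stronger than regular. A \emph{modification} is a
proper birational morphism of varieties. The \emph{projective completion}
of a line bundle is the $\PP^1$-bundle obtained by adding a section at
infinity to its total space. On the total space, the pullback of the
bundle has a \emph{tautological section}, which is a fiber coordinate
in any local trivialization.

A finite group is \emph{tame} if its order is invertible in $k$. A
\emph{$G$-variety} is a variety with an action of $G$ by
$k$-automorphisms, and $Y^G$ denotes the fixed locus of a $G$-variety $Y$.
When $k$ is algebraically closed and $\ell$ is invertible in $k$, we write
$\mu_\ell$ for the group of $\ell$th roots of unity. A function has
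\emph{weight} $a\in\ZZ/\ell$ if each $\zeta\in\mu_\ell$ multiplies it by
$\zeta^a$.

\begin{definition}\label{def:resolution}
A \emph{resolution} of a proper variety $V$ is a modification $Y\to V$
with $Y$ smooth and projective. If $V$ is a $G$-variety and the action
lifts to $Y$, it is a \emph{$G$-resolution}. When $V$ is already smooth,
we use the terms \emph{projectivization} and \emph{$G$-projectivization}.
\end{definition}

A projectivization is not required to be a sequence of blow-ups, or to be
an isomorphism over any prescribed open set.

\subsection{Main results and context}
\begin{theorem}[Failure over imperfect fields]\label{thm:imperfect}
Let $k$ be an imperfect field and let $n\ge3$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is a smooth proper $k$-rational variety of dimension $n$ that
admits no surjective morphism from a smooth projective variety.
\item There is a smooth proper geometrically integral algebraic space of
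dimension $n$ that is not birational to any smooth proper variety. In
particular, it has no smooth projective birational model.
\end{enumerate}
\end{theorem}

The theorem applies, for example, to every global function field. Its
dimension bound is sharp, since smooth proper curves and surfaces are
projective. Over perfect fields, Chow's lemma and resolution of
threefolds \citep{Hironaka,CossartPiltant} give projectivizations in
dimension three. Hence a field is perfect if and only if every smooth
proper threefold over it has a projectivization. Part~(1) also shows
that alterations do not help: the inseparable extension of the ground
field allowed in the theorem of \citet{deJong} can be necessary even
when the input is smooth and proper.

The proof rests on an elementary observation. If $Y$ is smooth, then the
fiber of a morphism $Y\to\PP^1$ over the inseparable point $s^p=t$ is
automatically regular. A smooth modification therefore cannot create a
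divisor in that fiber. We place there the curves that obstruct
projectivity.

Over an algebraically closed field there are no inseparable points, and
we use a different source of automatic regularity, the fixed loci of
tame groups. Fix distinct primes $\ell_1,\ell_2,\ell_3$ invertible in
$k$, with $\ell_1,\ell_2\ge5$, and put $m=\ell_1\ell_2\ell_3$. One can
take $m=70$ unless the characteristic is $2$, $5$, or $7$.

\begin{theorem}[Forced resolutions]\label{thm:forced}
Let $k$ be algebraically closed, and let $V$ be a proper variety of
dimension $n\ge1$. There is a smooth proper rational $\mu_m$-variety $X$
of dimension $n+5$ such that, for every $\mu_m$-projectivization $Y\to X$,
some connected component of $Y^{\mu_m}$ is a resolution of $V$.
\end{theorem}

The construction of $X$ is explicit and uses no resolution of
singularities. A version compatible with a further group action gives
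an equivalence.

\begin{theorem}[Projectivization and resolution]\label{thm:equivalence}
For an algebraically closed field $k$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every tame group $G$, every smooth proper $G$-variety has a
$G$-projectivization.
\item For every tame group $G$, every proper $G$-variety has a
$G$-resolution.
\end{enumerate}
\end{theorem}

Call a rule for projectivization \emph{canonical} if it is natural under
isomorphisms. All automorphisms then lift to its output. By
Theorem~\ref{thm:forced}, a canonical projectivization of smooth proper
\emph{rational} varieties would already give resolution of singularities
over $k$ in every dimension. Our last theorem drops the symmetry and
asks for smooth centers, as in the classical statement.

\begin{theorem}[Smooth centers]\label{thm:centers}
Let $k$ be algebraically closed. Suppose that every smooth proper variety
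over $k$ becomes projective after finitely many blow-ups with smooth
centers. Then $V\times\PP^1\times\PP^1$ has a resolution for every proper
variety $V$. In particular, the base change of $V$ to $k(t_1,t_2)$ has a
regular projective modification.
\end{theorem}

Projectivization by smooth blow-ups in characteristic zero goes back to
\citet{Moishezon}, who treated what are now called Moishezon manifolds.
Our starting point is the canonical projectivization of smooth complete
toric varieties by \citet[Theorem~1.3]{BakhtaryToric}, which works over
every field. Subsequently, \citet[Theorems~1.1 and 1.2]{BakhtaryGeneral}
constructed canonical \emph{normal} projective models over every field,
and canonical \emph{smooth} projective models of smooth proper algebraic
spaces in characteristic zero. The results above describe the gap between
these statements. The smooth theorem is false over every imperfect field,
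and over an algebraically closed field of characteristic $p$ it implies
resolution.

Several ingredients are classical. The gluing of blow-ups performed in
different orders is due to Hironaka
\citep[Appendix~B, Example~3.4.1]{Hartshorne}. Simultaneous resolutions
that exist only as algebraic spaces appear in \citet{ArtinBrieskorn}; see
also \citet{Matsumoto}. The persistence of a fixed point with distinct
nonzero weights is the mechanism behind the obstruction to simultaneous
resolution of \citet{Abhyankar}, and the same rule for weights underlies
the invariants of \citet{KPT}. What is new here is the use of inseparable
fibers to forbid the blow-ups that Hironaka's cycle requires, and the
construction of smooth varieties in which that cycle forces a resolution
of an arbitrary singular variety. We do not decide whether the conditions
of Theorem~\ref{thm:equivalence} hold in characteristic $p$. We also leave
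open whether projectivization with neither symmetry nor smooth centers
implies resolution, and whether the space in
Theorem~\ref{thm:imperfect}(2) can be replaced by a smooth proper scheme
having no smooth projective birational model.

Section~\ref{sec:gluing} gives the gluing construction used throughout.
Section~\ref{sec:imperfect} proves Theorem~\ref{thm:imperfect}.
Section~\ref{sec:tame} collects three lemmas on tame actions, and
Section~\ref{sec:forced} uses them to prove Theorems~\ref{thm:forced}
and~\ref{thm:equivalence}. Section~\ref{sec:centers} proves
Theorem~\ref{thm:centers}. Section~\ref{sec:infinitesimal} shows that
infinitesimal symmetries need not lift to any projectivization, even over
an algebraically closed field.

\section{Ordered blow-ups and Hironaka's cycle}\label{sec:gluing}

In this section $k$ is any field. We use a form of Hironaka's
construction in which the centers are smooth but need not meet
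transversally.

\subsection{Ordered blow-ups}\label{subsec:ordered}
Let $U$ be a smooth variety with a line bundle $\cL$, and let
$D_1,\ldots,D_r$ be distinct smooth prime divisors on $U$. In the
projective completion of $\cL$, blow up the copy of $D_1$ in the zero
section. The strict transform of the zero section is again isomorphic to
$U$. Blow up the copy of $D_2$ in it, and continue through $D_r$. We call
the result the \emph{ordered blow-up} of $(D_1,\ldots,D_r)$. Every center
is smooth, so the result is a smooth variety, however the $D_j$ meet.

Locally on $U$, let $y$ be a fiber coordinate and $f_j$ an equation of
$D_j$. Put $y_j=y/(f_1\cdots f_j)$ and $z_j=1/y_j$ for $0\le j\le r$.
The $j$th center has ideal $(y_{j-1},f_j)$, and by induction the ordered
blow-up is covered by the charts
\begin{equation}\label{eq:charts}
\begin{gathered}
 W_0=\Spec\OO_U[z_0],\qquad W_{r+1}=\Spec\OO_U[y_r],\\
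 W_j=\Spec\OO_U[y_{j-1},z_j]/(y_{j-1}z_j-f_j)\quad(1\le j\le r).
\end{gathered}
\end{equation}
The total transform $E_j$ of the $j$th exceptional divisor is prime,
because it contains none of the later centers. Its local equation is
\begin{equation}\label{eq:exceptional}
 1\ \text{ on }W_i\ (i<j),\qquad y_{j-1}\ \text{ on }W_j,\qquad
 f_j\ \text{ on }W_i\ (i>j).
\end{equation}
The fiber over a point lying on exactly $a$ of the divisors is a chain
of $a+1$ projective lines over the residue field of that point.

\subsection{Gluing two orders}
\begin{definition}\label{def:datum}
A \emph{crossing datum} consists of a smooth projective variety $S$, a
line bundle $\cL$ on $S$, distinct smooth prime divisors $D,D'$, a
decomposition $D\cap D'=C_1\sqcup C_2$ into nonempty closed sets, and
divisors $M_1,M_2$. Each $M_i$ is either empty or a smooth prime divisor
different from $D$ and $D'$, and we require
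\[
 (C_1\cup M_1)\cap(C_2\cup M_2)=\varnothing.
\]
We also require that $C_i$ be irreducible and not contained in $M_i$.
\end{definition}

\begin{construction}\label{con:gluing}
Over $S\setminus(C_2\cup M_2)$, take the ordered blow-up of $(D,M_1,D')$.
Over $S\setminus(C_1\cup M_1)$, take that of $(D',M_2,D)$. Empty divisors
are omitted. On the intersection of these two open sets the $M_i$ are
absent and $D,D'$ are disjoint, so the two blow-ups agree. They glue to a
smooth variety $X$. It is proper, since properness over $S$ is local on
$S$.

Give $C_i$ its reduced structure. Over a point of $C_i\setminus M_i$, the
fiber of $X\to S$ is a chain of three lines. The \emph{middle lines} form
a $\PP^1$-bundle over $C_i\setminus M_i$. Let $Z_i\subset X$ be its
closure, a subvariety of codimension two, and let $\eta_i$ be the generic
point of $Z_i$.
\end{construction}

\begin{lemma}[Hironaka's cycle]\label{lem:cycle}
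Let $\lambda_i$ be the middle line over a closed point
$c_i\in C_i\setminus M_i$, for $i=1,2$. Every line bundle $L$ on $X$
satisfies
\[
 \deg(L|_{\lambda_1})+\deg(L|_{\lambda_2})=0,
\]
where the degree on $\lambda_i$ is taken over the residue field $k(c_i)$.
\end{lemma}
\begin{proof}
The group $\Pic X$ is generated by pullbacks from the projective
completion of $\cL$ and by the exceptional prime divisors. The pullbacks
have degree zero on the middle lines, which are contracted. The divisors
over $M_1,M_2$ miss both lines. It remains to consider the divisors
$E,E'$ over $D,D'$.

Near $c_i$ we may use \eqref{eq:charts} with $r=2$. The middle line lies
in $W_1\cup W_2$ and has coordinate $y_1$. By \eqref{eq:exceptional},
$\OO(-E_1)$ is generated by $y_0$ on $W_1$ and by $f_1$ on $W_2$, with
ratio $y_1$. Thus $E_1$ has degree $-1$. The divisor $E_2$ cuts the line
in the reduced point $y_1=0$, and has degree $1$. The degrees of $(E,E')$
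are therefore $(-1,1)$ on $\lambda_1$ and $(1,-1)$ on $\lambda_2$.
\end{proof}

\begin{proposition}\label{prop:forced-center}
Let $f\colon Y\to X$ be a surjective morphism from a projective variety.
Then at least one of the fibers $f^{-1}(\eta_1)$, $f^{-1}(\eta_2)$ has
positive dimension.
\end{proposition}
\begin{proof}
Otherwise $f$ is finite over an open set $X^\circ$ containing $\eta_1$
and $\eta_2$. Choose middle lines $\lambda_i\subset Z_i$ meeting
$X^\circ$, distinct closed points $x_1,x_1'\in\lambda_1\cap X^\circ$, and
a closed point $x_2\in\lambda_2\cap X^\circ$. Since $Y$ is projective,
some effective Cartier divisor on $Y$ passes through a point above $x_1'$
and avoids the finitely many points above $x_1$ and $x_2$. Take a
component through the point above $x_1'$. Its image $\Delta$ is a prime
divisor on $X$, because $f$ is finite over $X^\circ$. This divisor
contains $x_1'$ but neither $x_1$ nor $x_2$. It has positive degree on
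$\lambda_1$ and nonnegative degree on $\lambda_2$, contrary to
Lemma~\ref{lem:cycle}.
\end{proof}

\section{Imperfect fields}\label{sec:imperfect}

\subsection{Regular fibers and a rational threefold}\label{subsec:threefold}
Let $k$ have characteristic $p>0$.

\begin{lemma}[Inseparable fibers are regular]\label{lem:regular-fiber}
Let $t\in k\setminus k^p$, and let $s$ be a regular function on a smooth
$k$-scheme $Y$. Then the closed subscheme $s^p=t$ is a regular divisor,
possibly empty.
\end{lemma}
\begin{proof}
Let $(R,\fm)$ be the local ring of $Y$ at a point where $\sigma=s^p-t$
vanishes. With $\tau=s-t^{1/p}$, we have
\[
 R\otimes_k k(t^{1/p})=R[\tau]/(\tau^p-\sigma).
\]
This is a local ring of dimension $\dim R$, and it is regular because
$Y$ is smooth. If $\sigma$ belonged to $\fm^2$, its embedding dimension
would be $\dim R+1$. Hence $\sigma\in\fm\setminus\fm^2$.
\end{proof}

For distinct $t_1,t_2\in k$, take $S=\PP^1\times\PP^1$ with coordinates
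$(s,z)$, and put
\begin{equation}\label{eq:threefold}
 D=\{z=0\},\qquad D'=\overline{\{z=(s^p-t_1)(s^p-t_2)\}}.
\end{equation}
Both curves are graphs of morphisms $\PP^1\to\PP^1$, so they are smooth.
They meet in two closed points $C_1,C_2$, where $C_i$ lies over the closed
point $c_i\in\PP^1$ at which $s^p-t_i$ vanishes. With $\cL$ trivial and
the $M_i$ empty, Construction~\ref{con:gluing} gives a smooth proper
$k$-rational threefold $X(t_1,t_2)$ with a morphism $s$ to $\PP^1$. Each
$Z_i$ is a single line in the fiber over $c_i$.

\begin{lemma}\label{lem:reducible}
Let $f\colon Y\to X(t_1,t_2)$ be a surjective morphism from a projective
threefold. For $i=1$ or $i=2$, the fiber of $Y\to\PP^1$ over $c_i$ has
two distinct irreducible components that meet.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:forced-center}, some prime divisor $E\subset Y$
maps onto one of the lines $Z_i$. It is an irreducible component of the
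fiber $Y_{c_i}$. Suppose that it is also a connected component. Let
$Y\to Y'\to X(t_1,t_2)$ be the Stein factorization. The first map is
proper and surjective with connected fibers, so the image of $E$ is a
connected component of $Y'_{c_i}$. This fiber is a Cartier divisor on the
threefold $Y'$, and so has pure dimension two. Since the second map is
finite, $f(E)$ has dimension two, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:imperfect}(1)]
Choose $t\in k\setminus k^p$ and put $X=X(t,t+1)$. We claim that
$X\times\PP^{n-3}$ has the required property. Otherwise, some smooth
projective variety $Y$ surjects onto $X$. If $\dim Y>3$, every fiber has
positive dimension, so every hyperplane section of $Y$ also surjects
onto $X$. An imperfect field is infinite, and Bertini's theorem gives a
smooth hyperplane section. Replace $Y$ by a component that surjects onto
$X$, and repeat until $\dim Y=3$. By Lemma~\ref{lem:regular-fiber}, both
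$Y_{c_1}$ and $Y_{c_2}$ are regular. Their irreducible components are
therefore disjoint, contrary to Lemma~\ref{lem:reducible}.
\end{proof}

\subsection{A nodal hypersurface}\label{subsec:nodal}
The preceding threefold is rational, so it does have smooth projective
birational models. To exclude these as well, we use a variety that is
finite over an abelian variety.

Fix $t\in k\setminus k^p$, put $\sigma=s^p-t$, and let $c\in\PP^1$ be the
point $\sigma=0$. Let $Q$ be an abelian threefold over $k$, for instance
the cube of an elliptic curve, with regular parameters $x,y,z$ at its
origin. Put $P=\PP^1\times Q$ and $q=(c,0)$. The maximal ideal $\fm$ of
$q$ has regular parameters $x,y,z,\sigma$. Let $\widetilde P$ be the
blow-up of $P$ at $q$, with exceptional divisor $E$. It is a regular
projective fourfold.

\begin{lemma}\label{lem:nodal}
There is a normal hypersurface $X_0\subset P$, ample as a divisor and
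containing $q$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The complement $X_0\setminus\{q\}$ is smooth.
\item A local equation at $q$ is congruent to $xy-z(z-\sigma)$ modulo
$\fm^3$.
\item The projection $X_0\to Q$ is finite.
\item The strict transform $\widetilde X_0\subset\widetilde P$ is a
regular ample divisor.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J\subset\OO_P$ be the ideal with stalk $(xy-z(z-\sigma))+\fm^3$ at
$q$ and equal to $\OO_P$ elsewhere. Let $L$ be the exterior product of
$\OO(1)$ and a very ample bundle on $Q$. Choose $d_0\ge1$ such that
$J\otimes L^{d_0}$ and $\fm\otimes L^{d_0}$ are globally generated. For
$d\ge2d_0+3$, let $X_0$ be cut out by a general section of $J\otimes L^d$.

Global generation gives (b). This linear system defines an immersion of
$P\setminus\{q\}$, so Bertini's theorem gives (a). Its restriction to any
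geometric fiber of $P\to Q$ is a vector space of dimension at least
$d-d_0+1>3$. Since $\dim Q=3$, a general member contains no such fiber,
which gives (c). By (b), $\widetilde X_0\cap E$ is a smooth quadric
surface over $k(c)$, so $\widetilde X_0$ is regular. Its class $dL-2E$ is
ample because $d>2d_0$. Finally, $X_0$ is a connected hypersurface with
one singular point, and hence is normal and integral.
\end{proof}

The last argument also applies over an algebraic closure, so $X_0$ is
geometrically integral.

\begin{lemma}\label{lem:factorial}
Every Weil divisor on $X_0$ has a positive multiple that is Cartier.
\end{lemma}
\begin{proof}
We first show that $\Pic\widetilde P\to\Pic\widetilde X_0$ has torsion
cokernel, using Frobenius as in \citet{BhattDeJong}. Let $I$ be the ideal
of $\widetilde X_0$, and let $N$ be a line bundle on $\widetilde X_0$.
The $r$th power of the absolute Frobenius of the subscheme $V(I^{p^r})$
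factors through $\widetilde X_0$. Thus $N^{p^r}$ extends to $V(I^{p^r})$.
The obstruction to extending a line bundle from $V(I^j)$ to $V(I^{j+1})$
lies in $H^2(\widetilde X_0,I^j/I^{j+1})$. This group vanishes for large
$j$, by Serre duality and Serre vanishing on the regular projective
threefold $\widetilde X_0$. For large $r$, the bundle $N^{p^r}$ therefore
extends to the formal completion of $\widetilde P$ along $\widetilde X_0$.

On a regular projective variety of dimension at least three, a vector
bundle on the formal completion along an ample divisor comes from a
vector bundle on an open neighborhood of that divisor
\citep[Expos\'e~XII, Corollaire~3.4]{SGA2}. Hence $N^{p^r}$ extends to an
open subset of $\widetilde P$, and by regularity to all of $\widetilde P$.

Now let $\Delta$ be a Weil divisor on $X_0$. Its strict transform on
$\widetilde X_0$ is Cartier, and $\Pic\widetilde P=\Pic P\oplus\ZZ E$.
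So a positive multiple of $\Delta$ is linearly equivalent on
$X_0\setminus\{q\}$ to the restriction of a Cartier divisor from $P$.
Since $q$ has codimension three, the equivalence holds on $X_0$.
\end{proof}

\begin{proposition}\label{prop:no-scheme}
There is no modification $g\colon Y\to X_0$ such that both the variety
$Y$ and its fiber $Y_c$ over $c$ are regular.
\end{proposition}
\begin{proof}
Suppose that there is one. We find a contracted curve lying in no
exceptional divisor, and then show that Lemma~\ref{lem:factorial} forbids
such a curve.

The fiber $F=(X_0)_c$ is an ample divisor on $Q_{k(c)}$, so it is
connected. It is regular away from $q$ by Lemma~\ref{lem:regular-fiber}.
At $q$ its tangent cone is $xy=z^2$, the cone over a smooth conic in every
characteristic. Thus $F$ is a normal surface with one ordinary double
point. Its minimal resolution is the blow-up of $q$, whose exceptional
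curve has discrepancy zero.

Since $X_0$ is normal, $g$ has connected fibers and is an isomorphism
over the generic point of $F$. The regular scheme $Y_c=g^{-1}(F)$ is
therefore integral, and $Y_c\to F$ is birational. It factors through the
minimal resolution \citep[Theorem~4.1]{Lipman}. Let $C\subset Y_c$ be the
strict transform of the exceptional curve of that resolution.

No $g$-exceptional divisor is contained in $Y_c$. Each of them thus lies
generically over the regular locus of $X_0$, and has positive discrepancy
\citep[\S2.1]{KollarSing}. Consequently $R=K_Y-g^*K_{X_0}$ is effective,
with support the union of all exceptional divisors. Since $Y_c=g^*F$,
adjunction gives
\[
 R|_{Y_c}=K_{Y_c}-(g|_{Y_c})^*K_F.
\]
The coefficient of $C$ on the right is zero. Hence $C$ lies in no
exceptional divisor of $g$.

Choose a closed point of $C$ outside the support of $R$. In an affine
neighborhood of it, take a function that vanishes at this point but not
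identically on $C$. This is where we use that $Y$ is a scheme. We obtain
a nonexceptional prime divisor $H\subset Y$ that meets $C$ and does not
contain it. By Lemma~\ref{lem:factorial}, a positive multiple of $g(H)$
is defined near $q$ by one function $e$, which vanishes at $q$. The
divisor of $e\circ g$ then contains $C$. But its components are $H$ and
exceptional divisors, none of which contains $C$.
\end{proof}

\subsection{A smooth small resolution}
\begin{lemma}\label{lem:small}
There is a smooth proper algebraic space $X$ with a morphism $X\to X_0$
that is an isomorphism away from $q$ and has fiber $\PP^1_{k(c)}$ over $q$.
\end{lemma}
\begin{proof}
We first put the local equation of $X_0$ in the form $x'y'-f_1f_2$, with
\begin{equation}\label{eq:morse}
 (x',y',f_1,f_2)\equiv(x,y,z,z-\sigma)\pmod{\fm^2}.
\end{equation}
These four elements generate $\fm$. An error in $\fm^j$, with $j\ge3$,
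can therefore be absorbed by changing them by elements of $\fm^{j-1}$,
which leaves an error in $\fm^{j+1}$. This gives a solution in the
completed local ring. By the approximation theorem of \citet{ArtinApprox},
there is a solution on an \'etale neighborhood $(P',q')$ of $(P,q)$ with
$k(q')=k(q)$. Shrink $P'$ so that $q'$ is both the only point over $q$ and
the only common zero of $x',y',f_1,f_2$.

Put $X_0'=X_0\times_PP'$, and define $X'\subset P'\times\PP^1$, with
homogeneous coordinates $(\alpha:\beta)$ on the last factor, by
\[
 \beta x'=\alpha f_1,\qquad \beta f_2=\alpha y'.
\]
The projection $X'\to X_0'$ is proper, is an isomorphism away from $q'$,
and has fiber $\PP^1_{k(c)}$ over $q'$. Since $d\sigma=0$ in
$\Omega_{P/k}$, the congruence~\eqref{eq:morse} shows that along this
fiber the two equations have differentials
\[
 \beta\,dx-\alpha\,dz,\qquad \beta\,dz-\alpha\,dy.
\]
They are independent for every $(\alpha:\beta)$. Thus $X'$ is smooth.

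Away from the diagonal, $X_0'\times_{X_0}X_0'$ lies over
$X_0\setminus\{q\}$. So $X'$ and the identity of $X_0\setminus\{q\}$
define a descent datum for the \'etale cover of $X_0$ by $X_0'$ and
$X_0\setminus\{q\}$. \'Etale descent is effective for algebraic spaces,
and gives $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:imperfect}(2)]
Let $X$ be as in Lemma~\ref{lem:small}, and let $Q'$ be an abelian variety
of dimension $n-3$. Suppose that a smooth proper variety $Y$ is birational
to $X\times Q'$. A rational map from a smooth variety to an abelian
variety is a morphism \citep[Theorem~3.1]{Milne}. Since $Y$ is normal and
$X_0\times Q'$ is finite over $Q\times Q'$, we obtain a modification
$Y\to X_0\times Q'$. Its fiber over $c$ is regular by
Lemma~\ref{lem:regular-fiber}.

Pass to the generic fiber over $Q'$. The field $K=k(Q')$ is separable over
$k$, so $t\notin K^p$, and $(X_0)_K$ has all the properties in
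Lemma~\ref{lem:nodal}. Regularity is preserved by localization. We have
thus found a regular modification of $(X_0)_K$ with regular fiber over
$c$. This contradicts Proposition~\ref{prop:no-scheme}, applied over $K$.
\end{proof}

\section{Tame actions and pencils}\label{sec:tame}

From now on $k$ is algebraically closed. We use repeatedly that the fixed
locus of a tame group on a smooth variety is smooth
\citep[Proposition~3.4]{Edixhoven}. In particular, its irreducible
components are its connected components.

\subsection{A fixed point that survives all blow-ups}
The next lemma passes from an equivariant resolution of a variety to a
resolution of a subvariety of codimension two.

\begin{lemma}[Persistent fixed components]\label{lem:persistent}
Let $\Gam$ be a tame group with a central subgroup $\mu_\ell$, where
$\ell\ge5$ is prime. Let $X$ be a proper $\Gam$-variety, and let
$Z\subset X$ be an invariant subvariety of codimension two that is fixed
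pointwise by $\mu_\ell$. Suppose that the local ring $\OO_{X,Z}$ is
regular, with parameters of distinct weights $a,b\in\ZZ/\ell$. Let
$f\colon Y\to X$ be a $\Gam$-resolution. Assume that $ab\ne0$, or that $f$
is not an isomorphism over the generic point of $Z$. Then some connected
component of $Y^{\mu_\ell}$ is a $\Gam$-resolution of $Z$.
\end{lemma}
\begin{proof}
We construct $\Gam$-stable two-dimensional regular local rings
\[
 \OO_{X,Z}=R_0\subset R_1\subset R_2\subset\cdots\subset k(X),
\]
all with residue field $k(Z)$. Each has parameters of distinct weights,
and both weights are nonzero for $R_j$ with $j\ge1$.

Let $u,v$ be parameters of $R_j$ of distinct weights $a',b'$. The two
lines they span in the cotangent space are preserved by $\Gam$, because
$\mu_\ell$ is central. So the two corresponding points on the blow-up of
the closed point are $\Gam$-stable. Their residue field is $k(Z)$, their
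parameters are $(u,v/u)$ and $(u/v,v)$, and their weights are
\[
 (a',\,b'-a')\qquad\text{and}\qquad(a'-b',\,b').
\]
If one weight is zero, say $b'=0$, the first pair is $(a',-a')$, whose
entries are distinct and nonzero. If $a'b'\ne0$, all four entries are
nonzero. The two pairs cannot both have equal entries, since $b'=2a'$ and
$a'=2b'$ would give $3a'=0$. We can therefore choose $R_{j+1}$ as one of
these two local rings.

The morphism $Y\times_X\Spec R_0\to\Spec R_0$ is a proper birational
morphism of regular two-dimensional schemes. It is a finite sequence of
blow-ups of closed points \citep[Theorem~4.1]{Lipman}. Hence some $R_j$ is
the local ring of a point of $Y$. By hypothesis, either $j\ge1$ or
$ab\ne0$, so both parameters of $R_j$ have nonzero weight.

Let $\widetilde Z$ be the closure of this point. It is $\Gam$-stable and
maps birationally onto $Z$, so $\mu_\ell$ fixes it pointwise. A function
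of nonzero weight vanishes on the fixed locus. Thus $\widetilde Z$ is an
irreducible component of $Y^{\mu_\ell}$, and is smooth and projective.
\end{proof}

\subsection{Invariant divisors and invariant pencils}
\begin{lemma}[Tame Bertini theorem]\label{lem:bertini}
Let a tame group $G$ act on a smooth projective variety $A$, and let
$\overline L$ be a very ample bundle on $A/G$. The pullback to $A$ of a
general section of $\overline L$ has smooth zero divisor. This divisor
may be taken transversal to any given smooth invariant closed subscheme.
\end{lemma}
\begin{proof}
Let $B\subset A$ be smooth, invariant, and closed; we include the case
$B=A$. For a subgroup $H\subset G$, the set $B_H$ of points with stabilizer
exactly $H$ is open in $B^H$, and so is smooth. At a closed point
$b\in B_H$, the completed local ring of $A/G$ is
$(\widehat\OO_{A,b})^H$. Averaging over $H$ shows that this ring surjects
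onto $\widehat\OO_{B_H,b}$. Thus $B_H\to A/G$ is unramified. By Bertini's
theorem for unramified morphisms \citep[Th\'eor\`eme~6.3]{Jouanolou}, a
general section vanishes transversally on each $B_H$. Its restriction to
$B$ therefore has nonzero differential at each of its zeros.
\end{proof}

In characteristic $p$, all fibers of a morphism from a smooth variety to
a curve may be singular. A condition at infinity excludes this.

\begin{lemma}\label{lem:pencil}
Let $A^+$ be a smooth projective $G$-variety, $H\subset A^+$ a smooth
invariant prime divisor, and $\varphi$ an invariant regular function on
$A^\circ=A^+\setminus H$. Suppose that locally along $H$ we have
$\varphi=g/v^N$, where $v$ is an equation of $H$, the positive integer $N$
is invertible in $k$, and $g$ is a regular function whose restriction to
$H$ vanishes transversally. Then there is a smooth projective $G$-variety
$A'$ containing $A^\circ$ as an open set, on which $\varphi$ extends to a
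morphism $A'\to\PP^1$ with only finitely many singular fibers.
\end{lemma}
\begin{proof}
The indeterminacy locus of $\varphi$ is $\{g=v=0\}$, which is smooth and
invariant. Blow it up. In the chart $v=gv_1$, the function
$1/\varphi=g^{N-1}v_1^N$ is regular. In the chart $g=vg_1$, we have
$\varphi=g_1/v^{N-1}$. After $N$ such blow-ups, $\varphi$ is a morphism on
a smooth projective $G$-variety $A'$. The points of $A'\setminus A^\circ$
at which $\varphi$ is finite lie in the last chart, where $\varphi=g_N$ is
a coordinate. So $d\varphi\ne0$ at those points.

Near $H$ we have
\[
 v^N\,d\varphi=dg-Ng\,\frac{dv}{v}.
\]
As a section of $\Omega_{A^+}(\log H)$, this form has no zero on $H$.
Indeed, its residue is $-Ng$, and where the residue vanishes it restricts
to $d(g|_H)\ne0$. The zero locus of $d\varphi$ in $A^\circ$ is therefore
closed in $A^+$, and hence proper. The regular function $\varphi$ takes
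finitely many values on it.
\end{proof}

\section{Forced resolutions}\label{sec:forced}

\subsection{A component of a fiber}\label{subsec:fiber}
We now build a crossing datum for which both $Z_1$ and $Z_2$ are locally
of the form $y_1z_2=\varphi$. Proposition~\ref{prop:forced-center} forces
one of them to be modified generically. One cyclic group then extracts a
resolution of that subvariety, and a second extracts a resolution of a
component of $\varphi=0$.

\begin{proposition}\label{prop:fiber}
Let a tame group $G$ act on a smooth projective variety $A'$. Let
$\varphi\colon A'\to\PP^1$ be a surjective invariant morphism with only
finitely many singular fibers, and let $B$ be an invariant irreducible
component of multiplicity one in $\varphi^{-1}(0)$. Put
$\Gam=G\times\mu_{\ell_1}\times\mu_{\ell_2}$. There is a smooth proper
$\Gam$-variety $X$, birational to $A'\times\PP^3$, such that for every
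$\Gam$-projectivization $Y\to X$, some connected component of
$Y^{\mu_{\ell_1}\times\mu_{\ell_2}}$ is a $G$-resolution of $B$.
\end{proposition}
\begin{proof}
Composing $\varphi$ with an automorphism of $\PP^1$ that fixes $0$, we may
assume that the fiber over $\infty$ is smooth.

\smallskip\noindent
\emph{Two disjoint copies of the fiber.}
On $\PP^1\times\PP^1$, with coordinates $(x,w)$, consider the following
four sections of the first projection:
\[
 C_1^0=\{w=0\},\qquad N_1^0=\{w=x\},\qquad
 C_2^0=\{w=\infty\},\qquad N_2^0=\{w=\beta+1/x\}.
\]
The curves $C_i^0$ and $N_i^0$ meet transversally in one point, over
$x=0$. For general $\beta\in k$ there are four other intersection points,
all transversal. They lie over $x=\infty$, over $x=-1/\beta$, and over the
two distinct roots of $x^2-\beta x-1$. For general $\beta$, the fibers of
$\varphi$ over these values are smooth. Let $T_0$ be the blow-up of these
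four points, and put
\[
 T=A'\times_{\PP^1}T_0.
\]
Over each point of $\PP^1$, at least one of $A'\to\PP^1$ and
$T_0\to\PP^1$ is smooth. Hence $T$ is smooth. It is flat over $A'$ with
generic fiber $\PP^1$, so it is a projective variety. The group $G$ acts
through the first factor.

The strict transforms of the four curves pull back to invariant sections
$C_1,N_1,C_2,N_2$ of $T\to A'$. By construction,
\begin{equation}\label{eq:sections}
 (C_1\cup N_1)\cap(C_2\cup N_2)=\varnothing,\qquad
 N_i|_{C_i}=\varphi^*(0)\ \text{ as divisors on }C_i\cong A'.
\end{equation}

\smallskip\noindent
\emph{The crossing datum.}
Put $d=\ell_1\ell_2$, and let $s$ be the canonical section of
$\OO_T(C_1+C_2)$. This bundle and its section come from $T_0$, and hence
from $T/G$. Let $L$ be the pullback of a sufficiently ample bundle on
$T/G$. By Lemma~\ref{lem:bertini}, the bundle
$\OO_T(C_1+C_2)\otimes L^d$ has an invariant section $h$ whose zero
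divisor is smooth and transversal to $C_1\cup C_2$.

Let $S\to T$ be the projective completion of $L^{-1}$, with tautological
section $\tau$. Let $M_i\subset S$ be the preimage of $N_i$, and put
\[
 D=\{\tau=0\},\qquad D'=\overline{\{s=h\tau^d\}}.
\]
We check that $D'$ is smooth. Along $\tau=0$ this follows from smoothness
of the divisor of $s$. Near infinity its equation is $h=s\tau^{-d}$, and
along the section at infinity we use smoothness of the divisor of $h$.
Elsewhere the derivative in $\tau$ is nonzero unless $h=s=0$, and there
$ds$ and $dh$ are independent. The divisor $D'$ is also irreducible. It
has no vertical component, since $s$ and $h$ have no common divisor, and
the polynomial $\tau^d-s/h$ is Eisenstein at $C_1$.

Identifying $D$ with $T$, we have $D\cap D'=C_1\sqcup C_2$. By
\eqref{eq:sections}, these divisors and the trivial bundle $\cL$ form a
crossing datum. Let $X$ be the variety of Construction~\ref{con:gluing}.
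It is a modification of $S\times\PP^1$, and so is birational to
$A'\times\PP^3$.

Let $y$ be the coordinate on the last factor of $S\times\PP^1$. The group
$G$ acts on $S$ and fixes $y$. Let the two cyclic groups act trivially on
$T$, and by
\[
 (\tau,y)\mapsto(\zeta\tau,\zeta y)\quad(\zeta\in\mu_{\ell_1}),\qquad
 (\tau,y)\mapsto(\zeta\tau,y)\quad(\zeta\in\mu_{\ell_2}).
\]
These actions commute and preserve the crossing datum. So $\Gam$ acts on
$X$ and preserves $Z_1$ and $Z_2$.

\smallskip\noindent
\emph{Local equations and weights.}
Work over a neighborhood in $T$ of the generic point of $B\subset C_i$,
and trivialize the bundles there. Put $f=s-h\tau^d$, and choose an
equation $g_i$ of $N_i$ that restricts to $\varphi$ on $C_i$. In the
notation of \eqref{eq:charts}, the ordered equations $(f_1,f_2,f_3)$ are
$(\tau,g_1,f)$ for $i=1$ and $(f,g_2,\tau)$ for $i=2$. The chart $W_2$ is
given by $y_1z_2=g_i$, where $y_1=y/f_1$. Its subscheme $\tau=f=0$ is the
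integral hypersurface
\begin{equation}\label{eq:conic}
 y_1z_2=\varphi
\end{equation}
in the product of $\Aff^2$ with an open subset of $A'$. Where
$\varphi\ne0$, its fibers are the middle lines with their endpoints
removed. This subscheme is therefore $Z_i\cap W_2$, and $\tau,f$ are
regular parameters of $\OO_{X,Z_i}$. Functions from $T$ have weight zero.
The remaining weights are listed in Table~\ref{tab:weights}.

\begin{table}[htbp]
\centering
\caption{Weights in the chart $W_2$ near $Z_1$ and near $Z_2$}
\label{tab:weights}
\begin{tabular}{@{}llrrrr@{}}
\toprule
Subvariety&Group&$\tau$&$f$&$y_1$&$z_2$\\
\midrule
$Z_1$, with $y_1=y/\tau$&$\mu_{\ell_1}$&$1$&$0$&$0$&$0$\\
&$\mu_{\ell_2}$&$1$&$0$&$-1$&$1$\\
\midrule
$Z_2$, with $y_1=y/f$&$\mu_{\ell_2}$&$1$&$0$&$0$&$0$\\
&$\mu_{\ell_1}$&$1$&$0$&$1$&$-1$\\
\bottomrule
\end{tabular}
\end{table}

\smallskip\noindent
\emph{The two fixed components.}
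Let $Y\to X$ be a $\Gam$-projectivization. By
Proposition~\ref{prop:forced-center}, it is not an isomorphism over
$\eta_i$ for some $i$. The group $\mu_{\ell_i}$ fixes $Z_i$ pointwise, and
the parameters $\tau,f$ have weights $1,0$. By Lemma~\ref{lem:persistent},
a connected component $\widetilde Z$ of $Y^{\mu_{\ell_i}}$ is a
$\Gam$-resolution of $Z_i$.

Over the generic point of $B\subset C_i$, the fiber of $X\to S$ is a chain
of four lines. Its middle node is the point $y_1=z_2=0$ of
\eqref{eq:conic}. Let $B^\flat\subset Z_i$ be the closure of this point.
It is $\Gam$-stable, has codimension two in $Z_i$, and maps birationally
onto $B$. Since $B$ has multiplicity one, $\varphi$ is a uniformizer of
$\OO_{A',B}$. By \eqref{eq:conic}, the ring $\OO_{Z_i,B^\flat}$ is then
regular, with parameters $y_1,z_2$.

Let $j$ be the index different from $i$. The group $\mu_{\ell_j}$ fixes
$B^\flat$ pointwise, and acts on $y_1,z_2$ with weights $1$ and $-1$ in
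some order. Apply Lemma~\ref{lem:persistent} to $\widetilde Z\to Z_i$.
Some connected component of $\widetilde Z^{\mu_{\ell_j}}$ is a
$\Gam$-resolution of $B^\flat$, and hence a $G$-resolution of $B$. It is
also a connected component of $Y^{\mu_{\ell_1}\times\mu_{\ell_2}}$.
\end{proof}

\subsection{An arbitrary divisor}
An arbitrary prime divisor is not a component of a fiber, and resolving
the base locus of a pencil through it is again a resolution problem. We
avoid this by adding a dimension. The divisor then appears as a fixed
locus inside a component of a fiber.

\begin{proposition}\label{prop:divisor}
Let a tame group $G$ act on a smooth projective variety $A$, and let
$V\subset A$ be an invariant prime divisor on which $G$ acts faithfully.
There is a smooth proper $(G\times\mu_m)$-variety $X$, birational to
$A\times\PP^4$, such that for every $(G\times\mu_m)$-projectivization
$Y\to X$, some connected component of $Y^{\mu_m}$ is a $G$-resolution
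of $V$.
\end{proposition}
\begin{proof}
Let $L$ be the pullback of a very ample bundle on $A/G$. Since $G$ acts
faithfully on $V$, the quotient map is \'etale at the generic point of
$V$. For a large multiple $e$ of $\ell_3$, there is thus an invariant
section $F$ of $L^e$ vanishing to order exactly one along $V$. Choose a
multiple $N>e$ of $\ell_3$ that is invertible in $k$. By
Lemma~\ref{lem:bertini}, there is an invariant section $F'$ of $L^N$ with
smooth zero divisor.

Let $A^\circ$ be the total space of $L^{-1}$, with tautological section
$u$, and let $\mu_{\ell_3}$ act by scaling $u$. The regular function
\[
 \varphi=u^eF+u^NF'=u^e\,(F+u^{N-e}F')
\]
is invariant under $G\times\mu_{\ell_3}$. Near the section at infinity of
the projective completion, it equals $(F'+v^{N-e}F)/v^N$ with $v=1/u$.
Lemma~\ref{lem:pencil} gives an equivariant smooth projective
compactification $A'$ of $A^\circ$ and a morphism $\varphi\colon A'\to\PP^1$
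with finitely many singular fibers.

Regard $V$ as a subvariety of the zero section. The ring $\OO_{A',V}$ has
regular parameters $u$ and $F+u^{N-e}F'$. Apart from the zero section,
exactly one component $B$ of $\varphi^{-1}(0)$ therefore contains $V$. It
is invariant and has multiplicity one, and $\OO_{B,V}$ is a discrete
valuation ring with uniformizer $u$.

Let $X$ be the variety given by Proposition~\ref{prop:fiber} for $B$ and
the group $G\times\mu_{\ell_3}$. For an equivariant projectivization
$Y\to X$, a connected component $\widetilde B$ of
$Y^{\mu_{\ell_1}\times\mu_{\ell_2}}$ is a $(G\times\mu_{\ell_3})$-resolution
of $B$. It is an isomorphism over the generic point of $V$, because
$\OO_{B,V}$ is a discrete valuation ring. The strict transform
$\widetilde V\subset\widetilde B$ is $G$-stable and is fixed pointwise by
$\mu_{\ell_3}$. Its generic equation $u$ has nonzero weight, so
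$\widetilde V$ is a component of $\widetilde B^{\mu_{\ell_3}}$. It is
therefore a connected component of $Y^{\mu_m}$ and a $G$-resolution
of $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forced}]
Chow's lemma gives a modification $V'\to V$ with $V'$ projective. A
general linear projection gives a finite birational morphism from $V'$
onto a hypersurface $V''\subset\PP^{n+1}$. Every resolution of $V''$
factors through its normalization, and hence through $V'$. It is
therefore a resolution of $V$. Apply Proposition~\ref{prop:divisor} to
$V''\subset\PP^{n+1}$, with $G$ trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equivalence}]
Condition (i) is a special case of (ii). Assume (i), and let $V$ be a
proper $G$-variety. Replacing $G$ by its image, we may assume that it acts
faithfully. Choose a modification $V'\to V$ with $V'$ projective. The
closure of the image of the rational map
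$V\dashrightarrow\prod_{\gamma\in G}V'$, $v\mapsto(\gamma v)_\gamma$, is an
equivariant projective modification of $V$. So we may assume that $V$ is
projective, and embed it equivariantly in a projective space $\PP$ with a
linear action.

The quotient map $\PP\to\PP/G$ is \'etale at the generic point of $V$.
Thus $\OO_{\PP,V}$ has a regular system of invariant parameters
$a_1,\ldots,a_r$. Let $V_j\subset\PP$ be the subvariety corresponding to
the prime ideal $(a_{j+1},\ldots,a_r)$. We obtain invariant subvarieties
\[
 V=V_0\subset V_1\subset\cdots\subset V_r=\PP.
\]
The group $G$ acts faithfully on each of them, and each
$\OO_{V_{j+1},V_j}$ is a discrete valuation ring.

We show by descending induction that each $V_j$ has a $G$-resolution. This
is clear for $j=r$. A $G$-resolution $A\to V_{j+1}$ is an isomorphism over
the generic point of $V_j$. The strict transform of $V_j$ is thus an
invariant prime divisor on $A$ with faithful action. By
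Proposition~\ref{prop:divisor} and condition~(i) for $G\times\mu_m$, it
has a $G$-resolution. This is also a $G$-resolution of $V_j$.
\end{proof}

\section{Smooth centers without symmetry}\label{sec:centers}

Throughout this section we assume the hypothesis of
Theorem~\ref{thm:centers}. The smooth subvarieties that we need now come
from the centers themselves, as in the usual deduction of resolution from
principalization \citep[Corollary~22]{KollarSeattle}. Each use of this
argument costs a factor $\PP^1$.

\begin{lemma}\label{lem:two-divisors}
Let $B_1,B_2$ be disjoint prime divisors on a smooth projective variety
$A$. Then $B_1\times\PP^1$ or $B_2\times\PP^1$ has a resolution.
\end{lemma}
\begin{proof}
Let $S$ be the projective completion of $\OO_A(B_1+B_2)$. Let $D$ be its
zero section and $D'$ the graph of the canonical section. These divisors
are smooth and linearly equivalent, and $D\cap D'=B_1\sqcup B_2$. Apply
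Construction~\ref{con:gluing} with $\cL=\OO_S(D)\cong\OO_S(D')$ and the
$M_i$ empty. The coordinate $y_1=y/f_1$ on the middle lines is a ratio of
two sections of $\cL$, so it does not depend on a trivialization. Thus
$Z_i\cong B_i\times\PP^1$.

Choose a sequence of blow-ups with smooth centers that makes $X$
projective, and discard the divisorial components of the centers. By
Proposition~\ref{prop:forced-center}, some center meets the preimage of
$\{\eta_1,\eta_2\}$. Consider the first such center. Up to that step, the
sequence is an isomorphism over both points. The center therefore contains
the generic point of the strict transform of some $Z_i$. Since this point
has codimension two, the strict transform is a component of the center.
It is a smooth proper modification of $Z_i$, and a second application of
the hypothesis makes it projective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centers}]
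We may assume that $n=\dim V\ge1$. As in the proof of
Theorem~\ref{thm:forced}, we may also assume that $V\subset\PP^{n+1}$ is
defined by an irreducible form $F$. We do not control which alternative
occurs in Lemma~\ref{lem:two-divisors}, and we will use that lemma twice.
We therefore arrange four copies of $V$.

Choose distinct points $q_{a,j}\in\Aff^{n+2}$, for $a\in\{0,1\}$ and
$j\in\{1,2\}$. Polynomials of bounded degree realize arbitrary jets of
order $\deg F$ at these points. Hence, for a large integer $N$ invertible
in $k$, there is a polynomial
\[
 \varphi=x_1^N+\cdots+x_{n+2}^N+(\text{terms of lower degree})
\]
such that $\varphi-a$ has initial form $F$ at $q_{a,j}$, in coordinates
translated to that point. The leading form of $\varphi$ defines a smooth
hypersurface in $\PP^{n+1}$ and is irreducible. Thus every $\varphi-a$ is
irreducible. By Lemma~\ref{lem:pencil}, $\varphi$ extends to a morphism on
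a smooth projective compactification of $\Aff^{n+2}$. Let $A$ be the
blow-up of this compactification at the four points.

Let $B_a\subset A$ be the closure of the strict transform of the affine
hypersurface $\varphi=a$. The prime divisors $B_0$ and $B_1$ lie in
different fibers, so they are disjoint. Lemma~\ref{lem:two-divisors} gives
a resolution $A_1\to B_a\times\PP^1$ for some $a$.

The exceptional divisors over $q_{a,1}$ and $q_{a,2}$ cut out two disjoint
Cartier divisors on $B_a$, each isomorphic to $V$. They are reduced, so
$B_a$ is regular at their generic points. The strict transforms of the two
copies of $V\times\PP^1$ are therefore disjoint prime divisors on $A_1$,
and each is a modification of $V\times\PP^1$. A second application of
Lemma~\ref{lem:two-divisors} gives a resolution of
$V\times\PP^1\times\PP^1$. Its generic fiber over $\PP^1\times\PP^1$ is a
regular projective modification of $V$ over $k(t_1,t_2)$.
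\end{proof}

\section{Infinitesimal symmetry}\label{sec:infinitesimal}

Theorem~\ref{thm:equivalence} concerns finite groups of automorphisms. In
characteristic $p$, the analogue of its first condition for group schemes
is false, already for the linearly reductive group scheme of $p$th roots
of unity. A vector field takes over the role of the inseparable point in
Section~\ref{sec:imperfect}.

\begin{proposition}\label{prop:vector-field}
Let $k$ be algebraically closed of characteristic $p>0$, and let
$t_1,t_2\in k$ be distinct and nonzero. The vector field
$\theta=s\,\partial/\partial s$ is regular on the smooth proper threefold
$X(t_1,t_2)$, but is not regular on any projectivization of it.
\end{proposition}
\begin{proof}
The equations in \eqref{eq:threefold} involve $s$ only through $s^p$, and
the same holds for $1/s$ near infinity. So $\theta$ annihilates local
equations of $D$ and $D'$, and hence the coordinates $y_j,z_j$ in
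\eqref{eq:charts}. It is therefore regular on $X(t_1,t_2)$.

Suppose that $\theta$ is regular on a projectivization $Y$. Since
$\theta(s)=s$, the differential $ds$ has no zero on $Y$ where
$s\ne0,\infty$. The fibers of $Y\to\PP^1$ over $c_1$ and $c_2$ are then
smooth, contrary to Lemma~\ref{lem:reducible}.
\end{proof}

Since $\theta^p=\theta$, this vector field generates an action of the
group scheme of $p$th roots of unity. Thus no smooth projectivization in
characteristic $p$ can be compatible with automorphism group schemes,
whether or not resolution of singularities holds.

\section*{Notation index}
\begin{center}
\small
\begin{tabular}{@{}llr@{}}
\toprule
Symbol&Meaning&Introduced in\\
\midrule
$m=\ell_1\ell_2\ell_3$&Order of the automorphism in Theorem~\ref{thm:forced}&\S\ref{sec:intro}\\
$W_j,\ y_j,\ z_j$&Charts and coordinates of an ordered blow-up&\eqref{eq:charts}\\
$S,\ \cL,\ D,\ D',\ C_i,\ M_i$&Parts of a crossing datum&Definition~\ref{def:datum}\\
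$Z_i,\ \eta_i$&Closure of the middle lines, and its generic point&Construction~\ref{con:gluing}\\
$X(t_1,t_2)$&Hironaka threefold with crossings at $s^p=t_i$&\S\ref{subsec:threefold}\\
$X_0$&Nodal threefold finite over an abelian variety&\S\ref{subsec:nodal}\\
$T$&Variety containing two disjoint copies of $\varphi^{-1}(0)$&\S\ref{subsec:fiber}\\
$B^\flat$&Closure of the middle node over $B$&\S\ref{subsec:fiber}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
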